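\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\begin{document}

\title{Linear Poincar\'e duality groups of dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an orientable $PD3$ group which is linear over some field is the fundamental group of a closed aspherical $3$--manifold. The same holds for pairs with toral boundary. The main step is to show that the atoroidal pieces of the torus decomposition are relatively hyperbolic. The recent solution of Cannon's conjecture then supplies the manifold.
\end{abstract}

\section{Introduction}

This paper concerns Wall's question whether every $PD3$ group is the fundamental group of a closed aspherical $3$--manifold \cite{Wall,Hillman}. Much of the theory of $3$--manifolds has been carried over to these groups with this question in view. The torus decomposition was developed by Kropholler \cite{Kr}, Dunwoody and Swenson \cite{DS} and Castel \cite{Castel}, and Scott and Swarup \cite{SS} obtained the full JSJ decomposition of a Poincar\'e duality pair. Reeves, Scott and Swarup \cite{RSS} analysed its edge splittings, and showed that in dimension $3$ its characteristic pieces are Seifert fibre spaces and $I$--bundles. These results reduce Wall's question to the atoroidal pieces.

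For an atoroidal piece the problem has two parts. The first, usually called weak hyperbolization, is to show that the group is hyperbolic relative to its boundary. The second is Cannon's conjecture, of which a proof was recently given in \cite{Cannon}. Weak hyperbolization is open. For $3$--manifolds its only known proof in general is Perelman's. Earlier, Gabai and Kazez \cite{GK} proved it for manifolds with genuine laminations, and Kapovich and Kleiner \cite{KK} proved it for $CAT(0)$ Poincar\'e duality groups. See \cite{HT} for a recent approach to Wall's question using quasimorphisms.

We prove weak hyperbolization for linear groups. No curvature condition, splitting or surface subgroup is assumed. The representation may have any degree and any characteristic, and need not be discrete. The group is not assumed to be finitely presented. We call a $PD3$ pair \emph{geometric} if it consists of the fundamental groups of a compact aspherical $3$--manifold and of its boundary components.

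\begin{theorem}[Main result]\label{main}
Let $(G,\partial G)$ be an orientable $PD3$ pair whose boundary is empty or consists of tori. If $G$ is linear over some field, then $(G,\partial G)$ is geometric. In particular, every linear orientable $PD3$ group is the fundamental group of a closed aspherical $3$--manifold.
\end{theorem}

It is enough that the atoroidal pieces be linear, and this weaker condition is also necessary (Corollary \ref{iff}). The preprint \cite{Cannon} is used only to pass from relative hyperbolicity to a manifold.

The proof is modelled on the torus theorem, with an invariant measure in place of the orbit of a torus. If hyperbolicity fails, there are large minimal surfaces with short boundary, and averaging their translates gives an invariant measure on a space of minimal tracks. Mosher and Oertel \cite{MO} made a similar construction with discs. We divide this space into classes, analogous to the cross-connected components of \cite{SS03}, and show that the classes are locally finite. Linearity then implies that either the classes have abelian stabilizers, or three tracks chosen at random have finite coarse intersection. In both cases the tracks turn out to bound thin regions, which contradicts the minimality of the original surfaces.

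In section \ref{prelim}, we collect known results and reduce the theorem to an isoperimetric inequality. In section \ref{tracks}, we construct the tracks. In section \ref{linear}, we study amenable actions of linear groups, and in section \ref{fixed} we prove a fixed point theorem. These are combined in section \ref{proof}. Section \ref{questions} contains some questions.

\section{Preliminaries}\label{prelim}

Throughout, $(G,\partial G)$ is an orientable $PD3$ pair in the sense of \cite{BE}, and $\partial G$ is a possibly empty family of subgroups isomorphic to $\Z^2$. Thus $G$ is torsion free, one-ended and of type $FP$. Conjugates of the groups in $\partial G$ are called \emph{peripheral}. We call the pair \emph{simple} if $G$ is not virtually polycyclic and every subgroup isomorphic to $\Z^2$ lies in a peripheral subgroup.

\begin{theorem}[\cite{Kr,DS,Castel,SS}]\label{torus}
The pair $(G,\partial G)$ splits as a finite graph of groups with edge groups $\Z^2$, in which each vertex is an orientable $PD3$ pair which is either geometric or simple. If $(G,\partial G)$ is simple, then the family $\partial G$ is malnormal.
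\end{theorem}

The last statement follows from Proposition 5.3 of \cite{SS}. For the fact that Seifert and virtually polycyclic pieces are geometric, see \cite{Hillman,RSS}. Geometric pairs glued along tori yield a geometric pair. Therefore, \emph{until the end of section \ref{linear}, we assume that $(G,\partial G)$ is simple and that $G$ is linear.}

\begin{lemma}\label{abelian}
Each nontrivial element of $G$ lies in a malnormal abelian subgroup which is peripheral or locally cyclic. Hence a subgroup of $G$ with a nontrivial solvable normal subgroup is abelian, and a finitely generated non-abelian subgroup is not amenable.
\end{lemma}

\begin{proof}
Let $a\neq1$, and let $N$ be the commensurator of $\langle a\rangle$. If a nontrivial power of $a$ lies in a peripheral subgroup $T$, then $N=T$ by malnormality. Otherwise let $1\ne g\in N$. A relation $ga^mg^{-1}=a^n$ in a $PD3$ pair implies $|m|=|n|$, by \cite{Castel}. So $\langle g^2,a^m\rangle$ is abelian for some $m\neq0$. It is not $\Z^2$, so $g$ and $a$ have a common nontrivial power. Thus a nontrivial finitely generated subgroup of $N$ has a central cyclic subgroup with periodic quotient. By the Tits alternative it is virtually solvable, hence virtually cyclic, hence cyclic. As $N$ is the commensurator of each of its nontrivial cyclic subgroups, it is malnormal. The remaining statements follow, using the Tits alternative again.
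\end{proof}

Let $X$ be the $2$--skeleton of a Rips complex of $G$. We take the parameter so large that $H_1(X;\Z_2)=0$ and each group in $\partial G$ spans a connected subcomplex. The vertex set of $X$ is $G$, and $G$ acts freely and cocompactly. Cochains have coefficients in $\Z_2$ and are regarded as sets of simplices. We write $A^*$ for the complement of $A\subset G$. A set is \emph{$H$--finite} if it lies in finitely many orbits of the subgroup $H$.

\begin{lemma}\label{duality}
\begin{enumerate}
\item Each finite $1$--cocycle on $X$ equals $\delta F$ for a finite set $F$.
\item Each non-zero element of $H^2(G;\Z_2G)$ has trivial stabilizer.
\item If $H$ is a finitely generated abelian subgroup and $\delta A$ is $H$--finite, then $A$ or $A^*$ is $H$--finite. In particular $G$ does not split over a cyclic subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
1) holds because $H^1(X;\Z_2)=0$ and $G$ has one end.

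2) By duality, a non-zero element corresponds to a finite set of at least two cosets of groups in $\partial G$. Now use malnormality.

3) Let $N=\Z_2G\otimes_H\Z_2^H$ be the module of $H$--finite subsets of $G$. We must show that $H^1(G;N)\cong H_2(G,\partial G;N)$ is zero. If $H$ is nontrivial and lies in a peripheral subgroup, then malnormality and Shapiro's lemma show that $H_i(\partial G;N)\to H_i(G;N)$ is an isomorphism for $i\geq1$. Otherwise $H$ is cyclic and meets each peripheral subgroup trivially, so that $H_2(G;N)$ and $H_1(\partial G;N)$ are zero. In both cases the exact sequence of the pair gives the result.
\end{proof}

We will use Cannon's conjecture in the following form.

\begin{theorem}\label{cannon}
A simple pair $(G,\partial G)$ such that $G$ is hyperbolic relative to $\partial G$ is geometric.
\end{theorem}

Indeed the boundary at infinity is a $2$--sphere, by \cite{BM} if $\partial G$ is empty and by \cite{MW} otherwise. By \cite{Cannon}, a torsion free hyperbolic group with boundary $S^2$ is a cocompact Kleinian group. Groves, Manning and Sisto \cite{GMS} showed that this statement implies that a torsion free group which is hyperbolic relative to copies of $\Z^2$, with Bowditch boundary $S^2$, is Kleinian. In that case, as $\chi(G)=0$, the compact core has toral boundary. Its boundary groups and the groups in $\partial G$ both represent the conjugacy classes of maximal subgroups isomorphic to $\Z^2$.

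Our aim is to find a constant $C$ with the following property.
\begin{equation}\tag{$*$}
\text{For each finite $1$--cochain $\eta$ there is a finite $F$ with }|\eta+\delta F|\leq C|\delta\eta|.
\end{equation}
The next result is a version of the familiar homological criterion for hyperbolicity.

\begin{proposition}\label{isop}
If $(*)$ holds, then $G$ is hyperbolic relative to $\partial G$.
\end{proposition}

\begin{proof}
Form $\widehat X$ from $X$ by coning off the graph spanned by each coset of each group in $\partial G$. Then $H_1(\widehat X;\Z_2)=0$, and each edge lies in finitely many triangles.

For complexes of finitely generated free $\Z_2G$--modules, the property that each boundary in a given degree has a primitive of linearly bounded size is invariant under chain homotopy equivalence. For suppose that $1-gf=dh+hd$, that $y$ is a boundary, and that $fy=dx$. Then $y=d(gx+hy)$. Duality gives a chain homotopy equivalence between $C^*(G;\Z_2G)$ and $C_{3-*}(G,\partial G;\Z_2G)$. Thus $(*)$ implies that each $1$--cycle $\gamma$ in $\widehat X$ bounds a chain of at most $C'|\gamma|$ triangles. If $\gamma$ is a circuit, we may take this chain to be connected along edges. So each edge lies in only finitely many circuits of each length, that is, the graph $\widehat X^{(1)}$ is fine.

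Let $p$ be a geodesic from $x$ to $y$ through $v$, and let $q$ be a path from $x$ to $y$ avoiding the ball of radius $t$ about $v$. Let $S$ be a chain bounded by $p+q$. For each integer $r$ with $|r-d(x,v)|<t/2$, the coboundary of the $r$--ball about $x$ contains just one edge of $p$. By parity, that edge is joined to an edge of $q$ through triangles of $S$ meeting this coboundary. This needs at least $t/2-2$ triangles, and different values of $r$ use different triangles. So the length of $q$ is bounded below by a quadratic function of $t$. By \cite{Bonk}, a geodesic space in which such detours grow superlinearly is hyperbolic. Thus $G$ is relatively hyperbolic in the sense of \cite{Bow}.
\end{proof}

Finally we recall some ergodic theory. Let $H$ be a countable torsion free group. An \emph{$H$--space} is a standard $\sigma$--finite measure space with a measure preserving action of $H$. Maps are measurable, and we ignore null sets. An $H$--space is the union of a \emph{dissipative} part, which has a fundamental domain, and a \emph{conservative} part, whose points we call \emph{recurrent}. This partition is unchanged on passing to a subgroup of finite index. An equivariant family of sets $V(\sigma)\subset H$ has \emph{finite intensity} if $\{\sigma:1\in V(\sigma)\}$ has finite measure, and similarly for sets of edges. We use the following standard facts.

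\begin{enumerate}
\item[(M1)] An extension of a dissipative space is dissipative. An extension of a conservative space with fibres of finite measure is conservative.
\item[(M2)] An equivariant non-empty set $V(\sigma)$ is infinite if $\sigma$ is recurrent. The converse holds if $V$ has finite intensity.
\item[(M3)] If a conservative space maps equivariantly to a countable $H$--set, then each fibre of positive measure is conservative for its stabilizer, which is therefore infinite.
\end{enumerate}

\emph{Amenability} of an $H$--space is meant in the sense of Zimmer \cite{Zimmer,AR}. It passes to subgroups and to extensions. Over an amenable space, any equivariant field of non-empty compact metric spaces carries an equivariant field of probability measures. For a free amenable action, the orbit relation on a subset of finite measure is generated by one measure preserving transformation \cite{CFW}. A non-zero amenable $H$--space has infinite measure unless $H$ is amenable.

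\section{Families of minimal tracks}\label{tracks}

We use tracks \cite{Dun}, with a variant of the length of Jaco and Rubinstein \cite{JR}. Make each triangle of $X$ equilateral with side $1$, and let $\Delta\geq1$ bound the number of triangles at an edge. A \emph{pattern} is a set $\eta$ of edges with a marked point $t_e\in(0,1)$ on each. In each triangle containing exactly two edges of $\eta$, join the marked points by a segment. The \emph{energy} of $\eta$ is the total length of the segments plus $\sum_e h(t_e)$, where $h(t)=\Delta/(t(1-t))\geq4\Delta$.

A \emph{finite change} of $\eta$ adds $\delta F$, with $F$ finite, and chooses finitely many marked points anew. We call $\eta$ \emph{minimal} if no finite change lowers its energy. This makes sense for infinite patterns. In a minimal pattern $|h'(t_e)|\leq\Delta$, so all $t_e$ lie in a fixed compact interval $I$.

Call two edges adjacent if they lie in a common triangle. A \emph{track} is a non-empty connected pattern which is a cocycle. It equals $\delta A$, and we call $A$ and $A^*$ its \emph{sides}. A minimal track is infinite, by Lemma \ref{duality}.

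Each component of a minimal cocycle pattern is a minimal track. For energy is additive over components, and is subadditive when two cocycles are added: each common edge saves at least $8\Delta$, and creates segments of total length at most $\Delta$.

\begin{proposition}\label{family}
Suppose that $(*)$ fails. Then there is a non-zero amenable $G$--space $(\Omega,\mu)$, with an equivariant assignment to each $\omega\in\Omega$ of a minimal track $W_\omega$ and a side $A_\omega$, and with an equivariant measure preserving involution exchanging the sides, such that the following hold.
\begin{enumerate}
\item The tracks $W_\omega$ have finite intensity.
\item On no invariant set of positive measure is there an equivariant choice of sides $U_\omega\in\{A_\omega,A_\omega^*\}$ of finite intensity.
\end{enumerate}
\end{proposition}

\begin{proof}
Each finite cochain can be changed to a finite pattern of least energy. For we may delete the components which are cocycles, and only finitely many edge sets of bounded size then remain. As $(*)$ fails, there are finite minimal patterns $\eta_n$ with $|\delta\eta_n|/|\eta_n|\to0$.

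The non-empty patterns with all marked points in $I$ form a locally compact space. Let $\mu_n$ give mass $1/|\eta_n|$ to each translate of $\eta_n$. The sum of $\mu_n\{\eta:e\in\eta\}$ over representatives $e$ of the edge orbits is $1$. So a subsequence converges vaguely to an invariant measure $\mu_\infty$ with the same property. Almost every pattern is a cocycle. It is also minimal, because a finite change which lowers energy still does so for nearby patterns. Let $\Omega$ consist of the triples (pattern, component, side), with counting measure over $\mu_\infty$. Then 1) holds.

Linear groups have property A, by \cite{GHW}. So for each $r$ there are $R$ and probability measures $\xi_x$, for $x\in G$, supported within distance $R$ of $x$, with $\|\xi_x-\xi_y\|_1\leq1/r$ when $d(x,y)\leq r$. Such families form a compact convex $G$--set. Decorate $g\eta_n$ with the family $x\mapsto g\xi_{g^{-1}x}$, pass to a further limit, and average over the decorations. We obtain such a family depending equivariantly on the pattern. This is Reiter's condition for $\mu_\infty$, so $\Omega$ is amenable.

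Suppose that 2) fails. The tracks for which both sides get chosen form an invariant set of finite measure, which is null as $G$ is not amenable. Let $U(\eta)$ be the sum modulo $2$ of the chosen sides of components of $\eta$. It is well defined, the set $B=\{\eta:1\in U(\eta)\}$ has finite measure, and $\eta+\delta U(\eta)$ is obtained from $\eta$ by deleting those components.

Let $O$ be a relatively compact set with $\mu_\infty$--null frontier, and put $U_O(\eta)=\{x:x^{-1}\eta\in O\}$. Let $E(\eta)$ be the part of the energy in a fixed set of orbit representatives of edges and triangles. Mark any new edges at their midpoints. As $U_O(\eta_n)$ is finite,
\[
\int E(\eta+\delta U_O(\eta))\,d\mu_n\geq\int E(\eta)\,d\mu_n .
\]
Both integrands are bounded, compactly supported and continuous $\mu_\infty$--almost everywhere, so the inequality holds for $\mu_\infty$. Letting $O$ tend to $B$ in measure, it holds with $U$ in place of $U_O$. But deleting a family of components of positive measure strictly lowers the integral.
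\end{proof}

We call the points of $\Omega$ \emph{walls}, and usually write $A$ for a wall with side $A$. By (M2), $\Omega$ is conservative. A \emph{subfamily} is an invariant subset of positive measure which is preserved by the involution. Proposition \ref{family}, and hence everything below, applies equally to any subfamily.

\begin{lemma}\label{oneend}
Almost every track $W_\omega$ has one end.
\end{lemma}

\begin{proof}
By amenability there are at most two ends \cite{Adams}. Suppose that a set of tracks $W$ of positive measure have two. Call $W^+\subset W$ a half of $W$ if it is a neighbourhood of one end and its complement is a neighbourhood of the other. Then $\delta W^+$ is finite, and its class in $H^2(G;\Z_2G)$ does not depend on the half. By (M3) and Lemma \ref{duality}, this class is zero.

So for some $L$ there is an edge $e$ of $W$ such that, for some half, $\delta W^+$ lies within distance $L$ of $e$ in $W$ and equals $\delta\eta$ with $|\eta|\leq L$. By (M2) there are infinitely many such edges. Taking two far apart, we obtain an arbitrarily large finite set $S\subset W$ and a cochain $\eta'$ with $|\eta'|\leq2L$ such that $S+\eta'$ is a cocycle. It equals $\delta F$ with $F$ finite, and adding it to $W$ lowers the energy.
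\end{proof}

Two walls are \emph{nested} if a side of one is contained in a side of the other, and otherwise they \emph{cross}. They \emph{touch} if their tracks have infinitely many common edges. The following is the usual exchange argument.

\begin{lemma}\label{nested}
Two one-ended minimal tracks which do not touch are nested.
\end{lemma}

\begin{proof}
All but finitely many edges of each track lie in one side of the other. So we can choose their sides $A$ and $A'$ so that $A-A'$ has finite coboundary, and hence is finite.

Make $\delta(A\cap A')$ and $\delta(A\cup A')$ into patterns using the old marked points. On an edge from $x\in A\cap A'$ to a vertex outside $A\cup A'$, give the point nearer to $x$ to $\delta(A\cap A')$. These patterns are finite changes of $\delta A$ and $\delta A'$ respectively, and the total energy has not increased. Indeed an edge from $A-A'$ to $A'-A$ saves at least $8\Delta$ and affects at most $2\Delta$ new segments, and elsewhere the triangle inequality applies. It follows that neither change alters the energy, so $\delta(A\cap A')$ is minimal.

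Suppose that $\delta A$ and $\delta(A\cap A')$ have the same marked point on an edge $e$. The derivative of energy with respect to $t_e$ vanishes for both. So the sums of the cosines of the angles made with $e$ by their segments agree. In each triangle at $e$, the segment of $\delta(A\cap A')$ lies weakly on the $A$ side of the segment of $\delta A$. Hence the segments coincide. As $\delta A$ is connected, it is contained in $\delta(A\cap A')$. The difference is a finite cocycle, which is empty by minimality. Thus $A\subset A'$.
\end{proof}

The sets $D\subset\Omega$ such that almost no pair in $D\times(\Omega-D)$ touches form a $\sigma$--algebra. We call its atoms \emph{classes}, and call two walls \emph{equivalent} if some class contains both. There are countably many classes, permuted by $G$. Almost every touching pair is equivalent, so almost every inequivalent pair is nested. Each class is \emph{connected} under touching, in the sense that almost any two of its points are joined by a set of paths, of some length, which has positive measure. See \cite{Janson} for these elementary facts.

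\begin{proposition}\label{finite}
Almost every wall lies in a class. For each edge $e$, only finitely many classes meet $\{\omega:e\in W_\omega\}$ in a set of positive measure.
\end{proposition}

\begin{proof}
Otherwise we will construct an $\mathbb R$--tree by counting, as in the construction of Haar measure. Compare \cite{Levitt}. An \emph{$n$--chain} is a sequence of walls $A_1\subset\dots\subset A_k$ in which consecutive walls are inequivalent and have at most $n$ common edges. For non-empty finite sets $P,Q\subset G$, let $d_n(P,Q)$ be the largest $k$ for which the $n$--chains with $P\subset A_1$ and $Q\subset A_k^*$ have positive measure in $\Omega^k$.

This is finite. For any two tracks in a chain have at most $n$ common edges, each contains an edge $e$ of a fixed path from $P$ to $Q$, and there are only finitely many connected sets of $n+1$ edges containing $e$. We have
\begin{gather}
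0\leq d_n(P,Q\cup\{x\})+d_n(P\cup\{x\},Q)-d_n(P,Q)\leq3,\label{add}\\
\min\bigl(d_n(\{x,y\},\{z,w\}),\,d_n(\{x,z\},\{y,w\})\bigr)\leq1.\label{four}
\end{gather}
The first inequality in (\ref{add}) follows by cutting a chain in two. For the second, take generic chains $A_1,\dots,A_k$ and $B_1,\dots,B_l$ for the two terms, where we may assume $k\geq2$ and $l\geq3$. One of $B_1,B_2$ is inequivalent to $A_k$, so is nested with it, and this forces $A_k\subset B_2$. Choose $j\in\{2,3\}$ with $B_j$ inequivalent to $A_{k-1}$. Then $A_1,\dots,A_{k-1},B_j,\dots,B_l$ is an $n$--chain. Inequality (\ref{four}) holds because almost no wall crosses both members of a generic inequivalent pair.

Let $Z_n$ be the maximum of $d_n(x,y)$ over adjacent vertices. If the proposition fails, then for each $k$ there is a set of positive measure of $k$--tuples of pairwise inequivalent walls through one edge. With suitable sides and order these are $n$--chains for large $n$, so $Z_n\to\infty$. Pass to a subsequence so that $d_n/Z_n$ converges to a function $d$. By (\ref{add}) and (\ref{four}), $d(x,y)$ is a non-zero invariant pseudometric on $G$ satisfying the four point condition. So $G$ maps equivariantly to an $\mathbb R$--tree $T$ which is spanned by its image, and $d(P,Q)$ is the distance between the convex hulls of $P$ and $Q$.

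Call a point of $T$ ordinary if it is neither a branch point nor in the image of $G$. All but countably many points are ordinary. An ordinary point divides $G$ into sets $V$ and $V^*$, and $d(V\cap F,V^*\cap F)>0$ for each finite $F$ meeting both. So for each $F$ and $k$, there is a set of positive measure of chains of length $k$ whose members agree with $V$ on $F$. It follows, as for (\ref{four}), that almost every wall is nested with $V$. Also $V$ is infinite, since tracks are infinite and connected.

We claim that arc stabilizers in $T$ are trivial. If $g\neq1$ fixes an arc, then $gV=V$ for some $V$ as above. Fix $e\in\delta V$, and take chains of length $5$ which agree with $V$ at the ends of $e$ and $ge$. After taking complements if necessary, we find a set of positive measure of chains with $V\subset A_1\subset A_2\subset A_3$. The sets $\Phi_i=\delta A_i\cap\delta V$ are finite for $i=2,3$, and we may take them to be the same for all these chains. Note that $\Phi_2\supset\Phi_3\supset\{e,ge\}$.

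Let $\Omega(\Phi)$ be the set of walls $A\supset V$ with $\delta A\cap\delta V=\Phi$. If $\Phi$ and $\Phi'$ meet and neither contains the other, then each wall in $\Omega(\Phi)$ crosses each wall in $\Omega(\Phi')$. If both sets have positive measure, they therefore lie in one class. This applies to $g^j\Phi_i$ and $g^{j+1}\Phi_i$. So for $i=2,3$, all the sets $\Omega(g^j\Phi_i)$ lie in a single class $C_i$. It also applies to $\Phi_2$ and $g^j\Phi_3$, where $j>0$ is least with $g^j\Phi_3\not\subset\Phi_2$. Thus $C_2=C_3$, although $A_2$ and $A_3$ are inequivalent. This proves the claim.

If $G$ fixed a point of $T$, the claim would force $T$ to be a star with one leg for each element of $G$. Then $V$ would be a single vertex for an ordinary point. So the action is nontrivial. By Rips theory for finitely generated groups \cite{Guirardel}, a finitely generated group acting minimally and nontrivially on an $\mathbb R$--tree with trivial arc stabilizers splits over a cyclic (possibly trivial) subgroup, unless the tree is a line. The first possibility contradicts Lemma \ref{duality}, and in the second $G$ is virtually abelian.
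\end{proof}

\section{Amenable actions of linear groups}\label{linear}

Let $J\leq H\leq G$. We say that an $H$--space is \emph{carried by} $J$ if it maps equivariantly to the set of non-empty finite subsets of $H/J$. This property is transitive, and is unchanged if $J$ is replaced by a subgroup of finite index. The \emph{dimension} of a subgroup is that of its Zariski closure, and we call it \emph{connected} if its closure is. In this section we prove the following.

\begin{proposition}\label{triple}
Each non-zero amenable $G$--space has an invariant subset $\Sigma$ of positive measure such that either $\Sigma$ is carried by an abelian subgroup, or $\Sigma^3$ is dissipative.
\end{proposition}

The proof uses boundary maps in the manner of Furstenberg and Zimmer \cite{Zimmer}. As $G$ need not be discrete over any local field, we use all local fields at once.

\begin{lemma}\label{places}
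Let $H$ be a torsion free subgroup of $GL_n(R)$, where $R$ is an infinite finitely generated domain, and let $\Sigma$ be an $H$--space. Suppose that, for each embedding of $R$ in a local field $k$, there is an equivariant map from $\Sigma$ to the probability measures on $GL_n(k)$. Then $\Sigma$ is dissipative.
\end{lemma}

\begin{proof}
By Noether normalization, after inverting an integer we may assume that $R$ is finite over $\mathcal O[x_1,\dots,x_d]$, where $\mathcal O$ is $\Z[1/q]$ or $\mathbb F_p[t]$. Let $S$ be the finite set of places at which $\mathcal O$ is unbounded. For $v\in S$, let $D_v$ be the $d$--th power of $[0,1]$ or of the valuation ring of the completion. At one place, multiply $D_v$ by a large scalar $L$. Give the disjoint union $D$ of these boxes the probability measure which is uniform on each box and gives them equal mass. Almost every $z\in D$ defines an embedding of $\mathcal O[x_1,\dots,x_d]$, which extends in finitely many ways to an embedding of $R$ in a local field. Let $|r|_z$ be the largest absolute value of $r$ under these extensions.

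We claim that, for each $N$, only finitely many $r\in R$ satisfy $|r|_z\leq N$ outside a set of measure $\varepsilon=1/(2|S|)$. Considering the minimal polynomial of $r$, it suffices to show that only finitely many $f\in\mathcal O[x_1,\dots,x_d]$ are bounded by a given $N'$ on half of each box.

A polynomial of degree $m$ which is bounded by $1$ on a fixed proportion of the unit box has coefficients bounded by $c^{m+1}$, where $c$ is independent of $m$. In one variable this follows by integrating $\log|f|=\log|a|+\sum\log|z-\alpha_i|$ over the subset in question, which bounds $|a|\prod\max(1,|\alpha_i|)$. The general case follows by Fubini's theorem and induction. Now apply the product formula to a non-zero coefficient of top degree in $f$. It gives $|L|^m\leq(N'c^{m+1})^{|S|}$. We choose $|L|>c^{|S|}$. Then $m$ is bounded, so the coefficients are bounded at all places, and the claim follows.

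Suppose that $\Sigma$ is not dissipative. After multiplying by a Bernoulli shift, we may assume that the action is free. Then there are a set $B$ of finite positive measure and a measure preserving map $T$ of $B$ with $T^j\sigma=h_j(\sigma)\sigma$, where the elements $h_j(\sigma)\in H$ are distinct for distinct $j$. For a given embedding, let $r(\sigma)$ be the least integer such that the measure assigned to $\sigma$ gives mass more than $1/2$ to $\{u:\|u\|,\|u^{-1}\|\leq r(\sigma)\}$. Then $\|h\|\leq r(h\sigma)r(\sigma)$.

So for almost every $z$, the measure of $\{\sigma\in B:\|h_j(\sigma)\|_z>N\}$ tends to zero as $N\to\infty$, uniformly in $j$. Integrating over $z$ and using the claim, we find a finite set $F\subset H$ such that, for every $j$, we have $h_j(\sigma)\in F$ on at least half of $B$. This is impossible, since for each $\sigma$ it holds for at most $|F|$ values of $j$.
\end{proof}

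\begin{lemma}\label{flags}
Let $H\leq G$ be connected and non-abelian. Let $\Sigma$ be an amenable $H$--space in which no invariant set of positive measure is carried by a subgroup of smaller dimension. Then $\Sigma^3$ is dissipative, and each abelian subgroup of $H$ acts dissipatively on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathbf L$ be the adjoint semisimple quotient of the Zariski closure of $H$. By Lemma \ref{abelian}, $H$ embeds in $\mathbf L$. Regard $\mathbf L$ as a split matrix group. As $G$ is finitely generated, the image of $H$ has entries in a finitely generated domain $R$. Fix an embedding of $R$ in a local field $k$, and let $\mathcal B$ be the variety of Borel subgroups of $\mathbf L$. Amenability gives an equivariant family of probability measures $\nu_\sigma$ on $\mathcal B(k)$.

We claim that each proper subvariety is $\nu_\sigma$--null for almost all $\sigma$. If not, consider the irreducible subvarieties of least dimension for which this fails. Two of them meet in a null set, so there are only countably many, and $H$ permutes them. Their stabilizers have smaller dimension than $H$. To each $\sigma$ for which one of them has positive mass, assign the finite set of those of largest mass. This shows that an invariant set of positive measure is carried by one of the stabilizers, contrary to hypothesis.

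There is a dense open set of triples in $\mathcal B^3$ which can be moved by a unique element of $\mathbf L(k)$ to the form $(B^+,B^-,uB^-)$, where $u$ lies in the unipotent radical of $B^+$ and has all simple root coordinates equal to $1$. So this set maps equivariantly to $\mathbf L(k)$. By the claim it has full measure for almost every $\nu_{\sigma_1}\times\nu_{\sigma_2}\times\nu_{\sigma_3}$. Lemma \ref{places} now shows that $\Sigma^3$ is dissipative.

Let $J\leq H$ be abelian. We may assume that its closure $\mathbf J$ in $\mathbf L$ is connected, and so lies in a Borel subgroup. This Borel subgroup meets a generic one in a torus. So the stabilizer in $\mathbf J$ of a generic point of $\mathcal B$ lies in the maximal torus of $\mathbf J$. It is therefore trivial, since a torus acting faithfully on an irreducible variety acts generically freely. The orbits of $\mathbf J(k)$ are locally closed \cite{Zimmer,BZ}, so the set of points with trivial stabilizer has a Borel transversal, and maps equivariantly to $\mathbf J(k)$. Again Lemma \ref{places} applies.
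\end{proof}

\begin{proof}[Proof of Proposition \ref{triple}]
Choose a connected subgroup $H$ of least dimension which carries an invariant set $\Sigma$ of positive measure. Suppose that $H$ is not abelian. Let $\Sigma_H$ consist of the points whose finite set of cosets contains $H$. By minimality, Lemma \ref{flags} applies to the $H$--space $\Sigma_H$. If an abelian subgroup of $G$ had recurrent points in $\Sigma$, then by (M3) a conjugate of one of its subgroups would lie in $H$ and have recurrent points in $\Sigma_H$. Thus all abelian subgroups act dissipatively on $\Sigma$.

If $\Sigma^3$ is not dissipative, choose a connected subgroup $J$ of least dimension which has recurrent points in $\Sigma^3$. We have just seen that $J$ is not abelian. Let $\Sigma'\subset\Sigma$ be maximal among countable unions of $J$--invariant sets carried by subgroups of $J$ of smaller dimension. By (M3) and the choice of $J$, the triples with an entry in $\Sigma'$ are dissipative for $J$. By Lemma \ref{flags}, so is $(\Sigma-\Sigma')^3$. This is a contradiction.
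\end{proof}

\section{A fixed point theorem}\label{fixed}

In this section $M$ is any finitely generated, torsion free, non-amenable group, and $(\Omega,\mu)$ is a non-zero $M$--space with an equivariant family of subsets $A_\omega\subset M$. We again call its points walls. Put $b(x)=\{\omega:x\in A_\omega\}$, and assume that $\mu(b(x)\triangle b(y))<\infty$ for all $x,y\in M$. Let $\Y$ be the space of sets $p\subset\Omega$ with $\mu(p\triangle b(1))<\infty$, with metric $\mu(p\triangle p')$. Then $M$ acts on $\Y$ by isometries. A non-empty bounded subset of $\Y$ has a canonical \emph{centre}: take the circumcentre of the indicator functions in the $L^2$ metric, and then the set on which it is at least $1/2$.

\begin{theorem}\label{fixedpoint}
Suppose that $\Omega$ is amenable, that $\Omega^3$ is dissipative, and that $\Omega$ is connected under the relation of forming a recurrent pair. Then $M$ fixes a point of $\Y$.
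\end{theorem}

Two examples explain the hypotheses. For a closed surface group acting on the half-planes of $\mathbb H^2$, with the Liouville measure, almost no pair is recurrent. For its product with $\Z$, all pairs are recurrent, but so are all triples. In neither case is there a fixed point.

We assume the hypotheses from now on. They imply that $\Omega$ is conservative. As $\Omega^3$ is dissipative,
\begin{equation}\label{mixing}
\mu(D\cap gD)\to0\text{ as }g\to\infty,\quad\text{whenever }\mu(D)<\infty .
\end{equation}
By recurrence, it follows that a conservative $M$--space has at most one equivariant map to $\Y$.

The first lemma is an elementary form of the rigidity of $\ell^2$--cocycles used by Peterson and Thom \cite{PT}. Extensions with countable fibres carry counting measure on the fibres.

\begin{lemma}\label{rank}
Let $\mathcal V$ and $\mathcal E$ be extensions with countable fibres of an amenable $M$--space $\Sigma$, with $\mathcal V$ conservative and $\mathcal E$ dissipative. Let $q$ be an invariant real function on $\mathcal V\times_\Sigma\mathcal E$. Suppose that $q(v,\cdot)-q(v',\cdot)$ has finite support whenever $v$ and $v'$ lie in the same fibre. Then it is zero.
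\end{lemma}

\begin{proof}
We may assume that the action on $\Sigma$ is free. If the lemma fails, there are sections $v,v',e$ over a set $B$ of finite positive measure with $q(v,e)\neq q(v',e)$, and such that the translates of $e(B)$ are disjoint. Let $T$ generate the orbit relation on $B$. Transporting the sections from $T^n\sigma$ to $\sigma$ gives stationary sequences $v_n,v_n',e_n$ in the fibres over $\sigma$, with the $e_n$ distinct.

The matrix $q(v_n,e_m)-q(v'_n,e_m)$ has non-zero diagonal entries and finitely supported rows. For some $L$, a positive density of rows are supported within distance $L$ of the diagonal. Choosing such rows more than $L$ apart, we see that the block $1\leq n,m\leq N$ has rank at least $cN$, for some $c>0$ and all large $N$. But $\mathcal V$ is conservative, so each value of $v_n$ or $v_n'$ recurs. By the ergodic theorem only $o(N)$ different values occur for $n\leq N$. So the rank is $o(N)$.
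\end{proof}

Let $\Pi$ be a Poisson process on $\Omega\times[0,\infty)$ with intensity $\mu\times dt$. We regard it as a set of walls with labels, defined on a probability $M$--space $Z$, which we may take to be free. Let $\Pi_t$ consist of the walls with label at most $t$. A \emph{$t$--cell} is a maximal subset of $M$ not separated by any wall of $\Pi_t$. Let $\Lambda_t$ be the $M$--space of pairs $(z,C)$, where $C$ is a $t$--cell.

We use two facts from \cite{LP}. By Mecke's formula, a configuration with $k$ distinguished walls may be regarded as an independent configuration together with $k$ walls chosen by the intensity measure. By Harris's inequality, decreasing events are positively correlated.

Call an $M$--space $\Sigma$ \emph{avoidable} if $\Sigma\times\Lambda_t$ is dissipative for all $t>0$. Each $M$--space has a largest avoidable invariant subset $\Sigma_a$. Its complement $\Sigma_e$ is conservative. For an invariant set $\Xi\subset\Sigma\times\Omega$ with fibres $\Xi_\sigma$, say that $\Sigma$ is \emph{elliptic on $\Xi$} if there is an equivariant choice of sets $p_\sigma\subset\Xi_\sigma$ differing from $b(1)\cap\Xi_\sigma$ by finite measure. If $\Xi=\Sigma\times\Omega$, this is an equivariant map to $\Y$, and we just say that $\Sigma$ is \emph{elliptic}.

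\begin{lemma}\label{step}
If $\Sigma$ is amenable and $\Xi\subset\Sigma\times\Omega$ is avoidable, then $\Sigma_e$ is elliptic on $\Xi$.
\end{lemma}

\begin{proof}
Call a $t$--cell $C$ recurrent for $\sigma$ if $(\sigma,z,C)$ is recurrent. By (M2), this means that for some set $B$ in a fixed exhaustion of $\Sigma$ by sets of finite measure, infinitely many $x\in C$ satisfy $x^{-1}\sigma\in B$. So the event that the $t$--cell of $x$ is recurrent for $\sigma$ is decreasing. Let $\theta(\sigma,x)$ be its probability. By partitioning $\Sigma_e$ into invariant sets, we may fix $t$ so that $\theta(\sigma,\cdot)$ is never identically zero.

For $0<s<t$, apply Lemma \ref{rank} over $\Sigma\times\Lambda_s$. Let the fibre of $\mathcal V$ consist of the recurrent $t$--cells in the given $s$--cell. Let the fibre of $\mathcal E$ consist of the walls of $\Pi_t-\Pi_s$ in $\Xi_\sigma$. By Mecke's formula $\mathcal E$ is an extension of $\Xi\times\Lambda_s$, and so is dissipative. Put $q(C,A)=1$ if $C\subset A$, and $0$ otherwise. We conclude that no such wall separates two such cells. Any two $t$--cells lie in a common $s$--cell for small $s$. So no wall of $\Pi_t$ in $\Xi_\sigma$ separates two recurrent $t$--cells. Harris's inequality gives
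\[
\exp\bigl(-t\,\mu((b(x)\triangle b(y))\cap\Xi_\sigma)\bigr)\geq\theta(\sigma,x)\,\theta(\sigma,y).
\]
Hence the sets $b(x)\cap\Xi_\sigma$, for those $x$ with $\theta(\sigma,x)>\frac12\sup\theta(\sigma,\cdot)$, form a bounded family. Let $p_\sigma$ be its centre.
\end{proof}

\begin{lemma}\label{elliptic}
The space $\Omega_e$ is elliptic.
\end{lemma}

\begin{proof}
By Lemma \ref{step}, $\Omega_e$ is elliptic on $(\Omega^2)_a$. It remains to show that $\Omega$ is elliptic on $\Xi=(\Omega^2)_e$. As $\Omega^3$ is dissipative, Lemma \ref{step} also gives an equivariant map $p:\Xi\to\Y$.

Over $(\sigma,z)\in\Omega\times Z$, let $\{A_i\}$ be the walls of $\Pi_1$ in $\Xi_\sigma$, and put $p_i=p(\sigma,A_i)$. The indices $i$ form a conservative space $\mathcal V$. The pairs $(j,k)$ of distinct indices form a dissipative space $\mathcal E$, since it is an extension of a subset of $\Omega^3$. For distinct $i,j,k$, write $j|ik$ if the wall $A_j$ belongs to just one of $p_i$ and $p_k$. For given $i$ and $k$ this holds for finitely many $j$.

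Put $q(i,(j,k))=1$ if the three indices are distinct and both $j|ik$ and $k|ij$ hold, and $0$ otherwise. The values at $i$ and $i'$ agree unless $j$ or $k$ lies in the finite set $\{i,i'\}\cup\{l:l|ii'\}$. For fixed $j$ only finitely many $k$ give a non-zero value, and conversely. So Lemma \ref{rank} shows that $q(i,(j,k))=q(j,(j,k))=0$. That is,
\begin{equation}\label{tree}
j|ik\text{ and }k|ij\text{ never hold together.}
\end{equation}

Regard $p_i$ as a function from the indices to $\{0,1\}$, with $p_i(i)=0$. By amenability, after passing to an extension with fibres of measure $1$, we can choose equivariantly a function $\eta$ in the pointwise closure of the $p_i$. Let $D_i$ be the set of $j\neq i$ with $\eta(j)\neq p_i(j)$.

If $j,k\in D_i$ are distinct, then $j|ik$ or $k|ij$. To see this, choose $l$ with $p_l=\eta$ at $j$ and $k$. If $l$ is $j$ or $k$, the assertion is immediate. Otherwise its failure would give $j|lk$ and $k|lj$, contrary to (\ref{tree}). Consequently, among any $m$ elements of $D_i$ there is one, $k$, for which $\#\{j:j|ik\}\geq(m-1)/2$. So if $D_i$ is non-empty, this finite number is minimized by a finite non-empty set of $k\in D_i$. These pairs $(i,k)$ form a conservative subset of $\mathcal E$, by (M1), which is impossible.

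Thus each $D_i$ is empty, and $j|ik$ never holds. By Mecke's formula, $p(\sigma,A)\cap\Xi_\sigma$ does not depend on $A\in\Xi_\sigma$, and we take this set as $p_\sigma$.
\end{proof}

\begin{lemma}\label{cost}
In a Cayley graph of $M$, the finite cycles span a dense subspace of the $\ell^2$--cycles.
\end{lemma}

\begin{proof}
This says that the first $\ell^2$--Betti number of $M$ is zero. By \cite{Gab2} it suffices to show that the orbit relation on $Z$ has cost $1$.

A \emph{selection} $w$ chooses measurably a wall $w(z)$ of $\Pi$. Let $\mathcal S_w$ relate $z$ to $gz$ when $w(gz)=gw(z)$. As $\Omega$ is amenable and conservative, $\mathcal S_w$ is hyperfinite with infinite classes. If $w(z)$ and $w'(z)$ are always equal or form a recurrent pair, then $\mathcal S_w\cap\mathcal S_{w'}$ has infinite classes.

Fix $w$, and for each generator $s$ put $w^s(z)=s^{-1}w(sz)$. By connectedness, any two walls of $\Pi$ are joined by a path of recurrent pairs in $\Pi$. So there are selections $w=w_0,w_1,\dots$, with consecutive ones related as above, such that $w_k(z)=w^s(z)$ for all large $k$. Let $\mathcal S$ be generated by all the $\mathcal S_{w_k}$, for all $s$. By \cite{Gab1}, a relation generated by a sequence of hyperfinite relations with infinite classes, each meeting an earlier one in a relation with infinite classes, has cost $1$. So $\mathcal S$ has cost $1$.

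Now $\mathcal S\cap\mathcal S_{w^s}$ has infinite classes, and $s$ carries $\mathcal S_{w^s}$ to $\mathcal S_w$. So $s$ is generated by $\mathcal S$ and the restriction of $s$ to any complete section of $\mathcal S\cap\mathcal S_{w^s}$. Such sections have arbitrarily small measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixedpoint}]
Let $p:\Omega_e\to\Y$ be given by Lemma \ref{elliptic}, and let $(\omega,\omega')$ be a recurrent pair with $\omega\in\Omega_e$. With positive probability there is a $1$--cell whose points $x$ have $b(x)=p(\omega)$ on all walls of $\Pi_1$. This cell is unique, so by (M1) it is recurrent for $(\omega,\omega')$, and hence for $\omega'$. Thus $\omega'\in\Omega_e$. Also $p(\omega)=p(\omega')$, by uniqueness of equivariant maps to $\Y$. So if $\Omega_e$ is not null, connectedness shows that $p$ is constant, and its value is a fixed point.

Now suppose that $\Omega$ is avoidable. Let $\Gamma_t$ be the subgraph of the Cayley graph formed by the edges not separated by a wall of $\Pi_t$. Let $\mathcal Z_t$ be its space of $\ell^2$--cycles, and $\mathcal N_t$ the closed span of its finite cycles. By Lemma \ref{cost}, as $s\to0$ the spaces $\mathcal N_s$ increase to a dense subspace of all $\ell^2$--cycles. These are equivariant fields of subspaces of finite von Neumann dimension, so $\dim(\mathcal Z_t\cap\mathcal N_s)\to\dim\mathcal Z_t$. Hence $\bigcup_s(\mathcal Z_t\cap\mathcal N_s)$ is almost surely dense in $\mathcal Z_t$. Here and below $s$ and $t$ are positive rationals.

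We claim that if $C$ is a $t$--cell and $A\in\Pi-\Pi_t$, then each $c\in\mathcal Z_t$ has zero flux through the edges of $\delta A$ in $C$. By avoidability, Mecke's formula and (M2), a wall with label greater than $s$ has only finitely many edges in each $s$--cell. So this flux is continuous in $c$, and we may assume that $c\in\mathcal N_s$ with $s<t$. Let $D$ be the $s$--cell containing $C$. The edges of $\delta A$ in $D$ meet finitely many $t$--cells. Intersect $A$ with finitely many sides of walls in $\Pi_t-\Pi_s$, which contain $C$ and exclude the others among these cells. The resulting set $Q$ has finite coboundary in $D$, so the flux of $c$ through this coboundary is zero. But its edges which lie in $\Gamma_t$ are exactly the edges of $\delta A$ in $C$. This proves the claim.

As $M$ is not amenable, for small $u>0$ the component of $1$ in $\Gamma_u$ is transient with probability $\theta>0$, by \cite{BLS}. Suppose that two transient components are separated by a wall $A\in\Pi_u$. Join them by a path, and choose $t<u$ smaller than the labels of all walls which cross it. There is an $\ell^2$ unit flow in $\Gamma_t$ which comes from infinity in one component, follows the path, and goes to infinity in the other. It has non-zero flux through $\delta A$, contrary to the claim. So all transient components lie in one $u$--cell. Harris's inequality now gives $\exp(-u\,\mu(b(x)\triangle b(y)))\geq\theta^2$ for all $x$ and $y$. Thus the orbit $b(M)$ is bounded, and its centre is fixed.
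\end{proof}

\section{Proof of the main result}\label{proof}

\begin{theorem}\label{hyperbolic}
If $(G,\partial G)$ is simple and $G$ is linear, then $G$ is hyperbolic relative to $\partial G$. In particular, a linear orientable $PD3$ group is word hyperbolic or contains $\Z^2$.
\end{theorem}

\begin{proof}
By Proposition \ref{isop} it suffices to prove $(*)$. Suppose that it fails, and take $\Omega$ from Proposition \ref{family}. Apply Proposition \ref{triple} to the quotient of $\Omega$ by its involution. After passing to a subfamily, either $\Omega$ is carried by an abelian subgroup or $\Omega^3$ is dissipative.

Let $C$ be a class, and let $M$ be its stabilizer. Let $S$ be the set of edges which lie in the tracks of a subset of $C$ of positive measure. By Proposition \ref{finite}, $S$ consists of finitely many $M$--orbits. Almost all tracks of $C$ lie in $S$, and touching tracks lie in the same component, so $S$ is connected. Hence $M$ is finitely generated.

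Call the components of the graph $X^{(1)}-S$ \emph{regions}. They fall into finitely many $M$--orbits, so the union $N$ of the $M$--finite regions is $M$--finite. Call the other regions \emph{deep}. For $x\in G$, put $b(x)=\{\omega\in C:x\in A_\omega\}$. This is constant on each region. We will find an $M$--invariant set $p\subset C$ such that
\begin{equation}\label{goal}
\mu(p\triangle b(1))<\infty,\quad\text{and}\quad b(x)=p\text{ for all }x\notin N .
\end{equation}

First suppose that $M$ is abelian. By Lemma \ref{duality}, almost every wall of $C$ has an $M$--finite side. So all deep regions lie in its other side. There is a deep region, since $G$ is not virtually abelian, and we let $p$ be the common value of $b$ on deep regions.

Next suppose that $M$ is not abelian. Then $\Omega$ is not carried by an abelian subgroup. For otherwise it is carried by a malnormal abelian subgroup $J$, by Lemma \ref{abelian}. By (M3), the union of the two finite subsets of $G/J$ assigned to a recurrent pair has infinite stabilizer, and so is a single coset. Touching pairs are recurrent by (M2). Thus one coset is assigned to all of $C$, and $M$ is conjugate into $J$.

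It follows that $\Omega^3$ is dissipative, and by Lemma \ref{abelian}, $M$ is not amenable. Touching pairs in $C$ are recurrent for $M$, by (M3). So Theorem \ref{fixedpoint} applies to the $M$--space $C$ with the sets $A_\omega\cap M$, and yields an $M$--invariant set $p$ with $\mu(p\triangle b(1))<\infty$. A deep region is infinite and has infinite complement. So its coboundary is an infinite subset of $S$, and its stabilizer in $M$ is infinite. For $x$ in this region, that stabilizer preserves the set $p\triangle b(x)$, which has finite measure. By (\ref{mixing}) this set is null. This proves (\ref{goal}).

For $\omega\in C$, let $U_\omega$ be $A_\omega^*$ if $\omega\in p$, and $A_\omega$ otherwise. Extend this choice equivariantly to the translates of $C$. Its intensity is
\[
\sum_{x\in M\backslash G}\mu(p\triangle b(x)),
\]
which is finite by (\ref{goal}). This contradicts part 2) of Proposition \ref{family}.
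\end{proof}

Theorem \ref{main} is a special case of the following.

\begin{corollary}\label{iff}
Let $(G,\partial G)$ be an orientable $PD3$ pair whose boundary is empty or consists of tori. Then $(G,\partial G)$ is geometric if and only if the groups of the simple vertices of its torus decomposition are linear.
\end{corollary}

\begin{proof}
If these groups are linear, then all the vertex pairs are geometric, by Theorems \ref{torus}, \ref{hyperbolic} and \ref{cannon}. The edge isomorphisms are induced by homeomorphisms of tori, and gluing gives the required manifold. Conversely, for a $3$--manifold the simple vertices are hyperbolic manifolds, by geometrization, so their groups are linear.
\end{proof}

\section{Some related questions}\label{questions}

Wall's question remains open for groups which are not known to be linear. Linearity entered our argument through the Tits alternative in Lemma \ref{abelian}, through property A in Proposition \ref{family}, and through Proposition \ref{triple}. The rest of the proof applies to any simple pair for which the conclusions of these three results hold.

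\begin{problem}
Does every $PD3$ group have property A?
\end{problem}

\begin{problem}
Does Proposition \ref{triple} hold for the spaces of minimal tracks of section \ref{tracks}, for every simple pair?
\end{problem}

Finitely generated linear groups and $3$--manifold groups are both residually finite. This suggests a next case to consider.

\begin{problem}
Is every residually finite $PD3$ group the fundamental group of a closed $3$--manifold?
\end{problem}

\end{document}
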